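\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{parskip}
\usepackage{hyperref}

\newcommand{\B}[1]{{\mathbf #1}}
\newcommand{\C}[1]{{\mathcal #1}}
\newcommand{\OP}{\operatorname}
\newcommand\Ham{\OP{Ham}}
\newcommand\Sp{\OP{Sp}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{question}[equation]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Distorted twists]{Distorted elements in the group of Hamiltonian diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct distorted Hamiltonian diffeomorphisms of closed aspherical K\"ahler manifolds. They show that Polterovich's undistortion theorem fails without its hyperbolicity hypothesis, and that the exponent in his lower bound under nonpositive curvature is optimal. The examples are products of two opposite twists. On a simply connected manifold of dimension at least six, such a product is distorted if and only if the first Chern class is not a multiple of the symplectic class.
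\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\sigma)$ be a closed connected symplectic manifold. An element $g\in\Ham(X,\sigma)$ of infinite order is {\bf distorted} if it belongs to a finitely generated subgroup in which the word length satisfies $|g^m|/m\to0$. Polterovich \cite[Theorem 1.6.A]{P} proved that if $\pi_2(X)=0$ then every nontrivial element of every finitely generated subgroup satisfies
$$
|g^m|\geq \text{const}\cdot v(m),
$$
where $v$ is the symplectic filling function of $X$. If $X$ is symplectically hyperbolic then $v$ is linear, so there are no distorted elements. Gal and K\k edra \cite{GK} deduced this case from a boundedness property of the cocycle of Ismagilov, Losik and Michor \cite{ILM}.

If $X$ merely has a metric of nonpositive curvature then the bound gives $\sqrt m$. For the two-torus the true growth is nevertheless linear, by Franks and Handel \cite{FH}. To our knowledge, no distorted element has been found on any manifold with $\pi_2(X)=0$. The following theorem shows that such elements exist and that the exponent $1/2$ cannot be improved.

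\begin{theorem}\label{T:sharp}
For every $\eps>0$ there are a closed K\"ahler manifold $(X,\sigma)$ admitting a Riemannian metric of nonpositive curvature, a finitely generated group $\Gamma\subset\Ham(X,\sigma)$, an element $g\in\Gamma$ and a constant $C$ such that for all $m\geq1$
$$
C^{-1}m^{1/2}\leq|g^m|\leq C\,m^{1/2+\eps}.
$$
\end{theorem}

\subsection{Distortion of twists}
Let $\mu(z)=\pi|z|^2$ and let $B=\{\mu<R\}\subset\B C^k$, where $k\geq1$. Suppose that $F\times B$ is symplectically embedded in $X$ as an open subset, where $F$ is a closed symplectic manifold, for example a point. Let $f\colon[0,R)\to\B R$ be a nonzero smooth function which is constant near $0$ and vanishes near $R$. The time-one map $\tau$ of $f\circ\mu$ is called a {\bf twist}. If $h\in\Ham(X,\sigma)$ displaces $F\times B$ then
$$
g=\tau\cdot h\tau^{-1}h^{-1}
$$
is called a {\bf double twist}. The differentials of its iterates grow linearly. Every nonempty open set supports a double twist.

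Whether a double twist is distorted turns out to depend on the first Chern class $c_1$ of the whole manifold.

\begin{theorem}\label{T:torus}
Let $\dim X\geq6$. Suppose that some map $T^3\to X$ pulls $[\sigma]$ and $c_1$ back to linearly independent classes. Then every double twist $g$ lies in a finitely generated subgroup of $\Ham(X,\sigma)$ in which
$$
|g^m|\leq m^{2/3+o(1)}.
$$
\end{theorem}

\subsection{U-elements}
Following \cite[1.6.D]{P}, an element of infinite order in a finitely generated group is a {\bf U-element} if $\liminf\log|g^m|/\log m=0$. Irreducible nonuniform lattices of higher rank contain such elements. Polterovich excludes Hamiltonian actions of these lattices on tori and on symplectically hyperbolic manifolds by excluding U-elements \cite[1.6.G, 1.6.J]{P}. The next theorem shows that this is impossible in general, even if $\pi_2(X)=0$.

\begin{theorem}\label{T:U}
Every double twist $g$ lies in a finitely generated subgroup of $\Ham(X,\sigma)$ in which $|g^m|=m^{o(1)}$, in each of the following cases:
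\begin{enumerate}
\item $\dim X\geq8$, and $[\sigma]$ and $c_1$ are linearly independent on $\pi_2(X)$;
\item $X$ is the eight-manifold with $\pi_2(X)=0$ constructed in Section~\ref{SS:U}.
\end{enumerate}
\end{theorem}

\subsection{Boundedness properties}
A class in $H^2(X;\B R)$ is {\bf hyperbolic} if the lift of a representing form to the universal cover has a bounded primitive. The argument of Gal and K\k edra, applied to the bundle of Lagrangian planes, gives a partial converse to the above theorems.

\begin{theorem}\label{T:undistorted}
If $a[\sigma]+b\,c_1$ is hyperbolic for some $(a,b)\neq(0,0)$ then no double twist is distorted.
\end{theorem}

\begin{corollary}\label{C:dichotomy}
Let $\dim X\geq6$ and let $\pi_1(X)$ be word hyperbolic, for example trivial. A double twist is distorted if and only if $[\sigma]$ and $c_1$ are linearly independent on $\pi_2(X)$.
\end{corollary}

The corollary is proved in Section \ref{S:applications}, which also contains examples.

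\subsection{The method}
Calegari and Freedman \cite{CF}, Avila \cite{A} and Militon \cite{Mi} obtain distorted diffeomorphisms by encoding a sequence of small diffeomorphisms in finitely many generators. Their constructions for rotations and other recurrent maps use contractions, which do not preserve volume. Our Lemma~\ref{L:storage} is a Hamiltonian substitute, modelled on the embedding trick of \cite{NN}. Since a twist is not recurrent, it does not suffice on its own.

The saving comes from dragging a symplectic torus around $X$ so that it returns with a different normal framing. Chekanov and Schlenk \cite{CS} use spheres in a related way to move Lagrangian tori. We obtain a Hamiltonian diffeomorphism which shears a neighbourhood of the torus. Conjugation by this shear turns slowly oscillating Hamiltonians into rapidly oscillating ones, and Fourier series assemble these into high powers of a twist.

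\section{Definition of a box}\label{S:box}

We use the normal form and neighbourhood theorems of symplectic geometry as in \cite{MS}. We write $S^1=\B R/\B Z$, $T^2=S^1\times S^1$, $e(t)=e^{2\pi it}$ and $\dim X=2n$. The time-one map of a Hamiltonian $H$ is denoted by $\phi(H)$. For the form $dx\wedge dy$ the flow is $\dot x=-H_y$, $\dot y=H_x$. We have $S^{-1}\phi(H)S=\phi(H\circ S)$ for symplectic $S$, and $\phi(G)\phi(H)=\phi(G+H)$ if $G$ and $H$ Poisson commute.

Let $Q=[-100,100]^2$ with the form $c\,dp\wedge dq$. The constant $c>0$ may be as small as we like. A {\bf box} is a compact subset of full dimension
$$
U=T^2\times Z\times Q\subset X
$$
on which $\sigma$ is the product form, equal to $dx\wedge dy$ on $T^2$. Here $Z$ is a compact symplectic manifold with corners. It is equipped with Poisson commuting functions $I\colon Z\to J$ and $\zeta\colon Z\to S^1$ whose flows are complete, where $J$ is a compact interval. We put $u=x+\zeta$. The function $\zeta$ is zero except in the proof of Theorem \ref{T:sharp}.

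A smooth function on $U$ extends to $X$. If its flow on $U$ is complete, its time-one map is therefore the restriction of an element of $\Ham(X,\sigma)$. Up to the end of Section \ref{S:words}, all generators preserve $U$, and we ignore what they do outside $U$.

A {\bf shear} is an element $S\in\Ham(X,\sigma)$ which preserves $U$ and the functions $I,p,q$, and satisfies
$$
u\circ S=u+\varphi(I)
$$
for a smooth function $\varphi\colon J\to\B R$. A box has {\bf order} $r\geq1$ if it has shears $S_1,\ldots,S_r$ such that $\det(\varphi_i^{(s)})_{1\leq i,s\leq r}$ vanishes nowhere and $\varphi_1$, taken modulo one, embeds $J$ in $S^1$.

A box of order one is {\bf Anosov} if the following conditions hold.
\begin{enumerate}
\item $\zeta=0$ and $Z=Z'\times Q'$, where $Q'$ is a copy of $Q$ with coordinates $p',q'$, and $I$ is a function on $Z'$.
\item The shear $S_1$ preserves $p',q'$ and adds a constant $y_0$ to $y$.
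\item Some $\widehat A\in\Ham(X,\sigma)$ preserves $U$ and $I,p,q,p',q'$, and acts on $(x,y)$ by the matrix $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.
\end{enumerate}

Let $U_0=\{|p|,|q|\leq1\}\subset U$. Let $U_1=U_0\cap\{|p'|,|q'|\leq1\}$ for an Anosov box and $U_1=U_0$ otherwise. The {\bf core} of the box is
$$
W=U_1\cap\{|u|,|y|\leq1/100\}.
$$

\begin{proposition}\label{P:box}
Let $f$ be a smooth function of $I$. There is a finitely generated subgroup of $\Ham(X,\sigma)$ with elements $w_m$, $m\geq1$, such that
$$
w_m=\phi(mf)\ \text{ on } W,\qquad |w_m|\leq m^{\gamma+o(1)}.
$$
Here $\gamma=\frac{r+1}{2r+1}$ for a box of order $r$, and $\gamma=0$ for an Anosov box.
\end{proposition}

\subsection{The basic identity}
Fix an odd function $\ell\colon S^1\to[-1,1]$ of Gevrey class two with $\ell(t)=t$ for $|t|\leq1/4$. The Fourier coefficients of $\ell$ and $\ell^2$ are $O(\exp(-c_0\sqrt{|j|}))$ for some $c_0>0$.

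The map $V=\phi(-\ell(y)f)$ preserves $y$, $I$ and $\zeta$. Where $|y|\leq1/4$, it adds $f$ to $x$. Let $M$ and $N$ be integers. On the set $\{|u-Nf|<1/4\}$ the function $-M\ell(u-Nf)$ has differential $-M\,dx-M\,d\zeta+MN\,df$. The flow of $x$ rotates the coordinate $y$, so it has period one. Hence
\begin{equation}\label{Eq:basic}
\phi\bigl(-M\ell(u-Nf)\bigr)=\phi(\zeta)^{-M}\phi(MNf)
\quad\text{on }\{|u-Nf|<1/4\}.
\end{equation}
Thus a Hamiltonian of amplitude $M$ produces the $MN$-th power of $\phi(f)$. Our task is to write the left hand side as a short word.

\section{Estimates of the word length}\label{S:words}

Fix a smooth function $\xi$ supported in $(-2,2)$ and equal to one on $[-1,1]$. Fix a smooth function $\chi\geq0$ supported in $(-1,1)$ with $\sum_{j\in\B Z}\chi(t-j)=1$.

\subsection{Storing a sequence of Hamiltonians}

\begin{lemma}\label{L:storage}
Let $G_1,G_2,\ldots$ be smooth functions on $T^2\times Z$ with complete flows. Suppose that $\|G_i\|_{C^s}=O(i^{-s})$ for every $s$. Then there are finitely many elements of $\Ham(X,\sigma)$ such that each $\phi(G_i)$ agrees on $U_0$ with a word in them of length at most $\exp(C\log^2(i+1))$.
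\end{lemma}

\begin{proof}
We place the functions $G_i$ over disjoint thin rectangles in $Q$, extract one of them by a commutator, and spread it over $U_0$ by translations.

Let $\vartheta=\sqrt{101}-10<1/20$. Since $\vartheta^2=1-20\vartheta$, we have $\vartheta^k=a+b\vartheta$ with integers satisfying $|a|+|b|\leq21^k$. Let $T_t$ be a Hamiltonian flow supported in the interior of $Q$ which, for $|t|\leq5$, translates $\{|p|\leq5,\ |q|\leq40\}$ by $t$ in the direction of $p$. Our first two generators are $T_1$ and $T_\vartheta$.

Let $\delta_k=\vartheta^{3k}$. For $2^{k-1}\leq i<2^k$ put
$$
p_i=\vartheta^k+4i\delta_k,\qquad
\psi_i=\chi\Bigl(\frac{p-p_i}{\delta_k}\Bigr)\,\xi(q/2).
$$
The function $\psi_i$ is supported in $R_i=\{|p-p_i|\leq\delta_k,\ |q|\leq4\}$. These rectangles are disjoint, and $R_i\subset\{\vartheta^k<p<1.1\,\vartheta^k\}$. Since $\delta_k^{-1}$ is bounded by a polynomial in $i$, the sum $\sum\psi_iG_i$ is smooth. Its time-one map $\Pi$ is our third generator.

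Next let
$$
E_k=10c\,(p+\vartheta^k)\,\xi\Bigl(\frac{p+\vartheta^k}{\delta_k}\Bigr)\,\xi(q/20).
$$
These functions are supported in the disjoint strips $|p+\vartheta^k|\leq2\delta_k$. The map $\phi(E_k)$ translates $\{|p+\vartheta^k|\leq\delta_k,\ |q|\leq4\}$ by $10$ in the direction of $q$. The sum $\sum2^{-k^2}E_k$ is smooth. Its time-one map $\Xi$ is our fourth generator.

Fix $i$ and the corresponding $k$. Let $t=p_i+\vartheta^k$ and
$$
\Xi_i=T_t\,\Xi^{2^{k^2}}\,T_{-t}.
$$
This map moves only points of the strips $|p-t+\vartheta^l|\leq2\delta_l$, $l\geq1$. For $l<k$ the strip lies in $\{p<0\}$. For $l>k$ it lies in $\{1.9\,\vartheta^k<p<2.1\,\vartheta^k\}$. The strip with $l=k$ meets no rectangle other than $R_i$. So $\Xi_i$ translates $R_i$ by $10$ and fixes the other rectangles pointwise. It follows that
$$
\Pi\,\Xi_i\,\Pi^{-1}\Xi_i^{-1}=\phi(\psi_iG_i)\cdot\Xi_i\,\phi(\psi_iG_i)^{-1}\Xi_i^{-1}.
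$$
The second factor is supported over $\Xi_i(R_i)\subset\{6\leq q\leq14\}$.

Conjugate this commutator by $T_{j\delta_k-p_i}$, where $|j|\leq\delta_k^{-1}+1$. On $\{|q|\leq4\}$ the result is the time-one map of
$$
\chi(p/\delta_k-j)\,\xi(q/2)\,G_i.
$$
On $\{|q|\leq2\}$ these Hamiltonians Poisson commute and their flows preserve $p$. At most two of them act at a given value of $p$. Each changes $q$ by at most $C\delta_k^{-1}\|G_i\|_{C^0}$, which is less than $1/2$ for large $i$. Thus a point of $U_0$ stays in $\{|q|\leq2\}$, and the product over $j$ equals $\phi(G_i)$ on $U_0$.

Each translation used has length at most $C^k$, so the whole word has length at most $C^k2^{k^2}$. For the finitely many remaining $i$, add $\phi(G_i)$ to the generators.
\end{proof}

\subsection{Trigonometric polynomials}
From now on we use $t=\varphi_1(I)$ as the coordinate on $J$. A {\bf polynomial of level} $\nu$ is a finite sum of terms $a\cos2\pi(ju+lt)$ and $a\sin2\pi(ju+lt)$, where
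$$
1\leq j\leq\nu^3,\qquad l\in\B Z,\qquad a\in2^{-\nu^2}\B Z.
$$
Its {\bf size} is the sum of $1+|a|$ over all terms. Its {\bf degree} is the largest $|l|$.

In an Anosov box we shall also use the functions
$$
E=-c\,q'\,\xi(p'/3)\,\xi(q'/3),\qquad
P_d=\eps_d\,(p')^d\,\xi(p'/3)\,\xi(q'/3),\quad d\geq1.
$$
We choose $\eps_d>0$ so small that Lemma \ref{L:storage} applies to the sequence $P_d$ and that $d\,4^d\eps_d\leq c$. We also arrange that $1/(d!\,\eps_d)$ is an integer.

\begin{lemma}\label{L:polynomials}
There is a finitely generated group $\Gamma_0\subset\Ham(X,\sigma)$, containing the shears $S_i$, with the following properties. Let $G$ be a polynomial of level $\nu$, size $\Sigma$ and degree $D$.
\begin{enumerate}
\item On $U_0$, the map $\phi(G)$ agrees with a word of length at most $2^{o(\nu)}\Sigma+4D$.
\item If the box is Anosov then, on $U_0$, the map $\phi(EG)$ agrees with a word of length at most $(2^{o(\nu)}+C\log(D+2))\Sigma$, and each $\phi(P_d)$ agrees with some word.
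\end{enumerate}
The term $o(\nu)$ does not depend on $G$.
\end{lemma}

\begin{proof}
For $\nu=1,2,\ldots$ in turn, list the functions $2^{-b}\cos2\pi(ju+lt)$ and $2^{-b}\sin2\pi(ju+lt)$ with
$$
0\leq l<j\leq\nu^3,\qquad\sqrt\nu\leq b\leq\nu^2.
$$
A function listed at stage $\nu$ has index $O(\nu^9)$ and $C^s$-norm $O(\nu^{3s}2^{-\sqrt\nu})$. By Lemma \ref{L:storage}, its time-one map is a word of length $2^{o(\nu)}$. A coefficient $a$ is a signed sum of at most $2^{\sqrt\nu+1}|a|+\nu^2+1$ of the numbers $2^{-b}$. So a term of $G$ with $0\leq l<j$ requires $2^{o(\nu)}(1+|a|)$ letters.

An arbitrary term is such a term composed with $S_1^d$, where $d=\lfloor l/j\rfloor$ and $|d|\leq D$. All terms Poisson commute, so we may order them by $d$. The conjugating powers of $S_1$ then telescope and contribute at most $4D$ letters. This proves (1).

For (2), store also the products of the listed functions with $E$, and the functions $P_d$. The action of $S_1$ and $\widehat A$ on $(x,y,I)$ factors through the group $\B Z^2\rtimes_A\B Z$, in which $\B Z^2$ is exponentially distorted \cite[Chapter 3]{G2}. Hence a word of length $O(\log(|d|+2))$ in $S_1$ and $\widehat A$ acts on $x,y,I,p,q,p',q'$ as $S_1^d$ does. Conjugate by this word instead of $S_1^d$.
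\end{proof}

We say that a sequence $G_\nu$ of smooth functions of $(u,I)$ has {\bf cost} $\beta\geq0$ if, in some finitely generated subgroup of $\Ham(X,\sigma)$, the maps $\phi(G_\nu)$ agree on $U_1$ with words of length at most $2^{(\beta+o(1))\nu}$.

\begin{lemma}\label{L:approximation}
Suppose that for all $\eps>0$ and $s$, and all sufficiently large $\nu$, there is a function $G'_\nu$ of $(u,I)$ such that $\|G_\nu-G'_\nu\|_{C^s}\leq2^{-\nu}$ and $\phi(G'_\nu)$ agrees on $U_1$ with a word in $\Gamma_0$ of length at most $2^{(\beta+\eps)\nu}$. Then $G_\nu$ has cost $\beta$.
\end{lemma}

\begin{proof}
Let $\eps\to0$ and $s\to\infty$ sufficiently slowly with $\nu$. Then Lemma \ref{L:storage} applies to the sequence $G_\nu-G'_\nu$, and $\phi(G_\nu)=\phi(G'_\nu)\phi(G_\nu-G'_\nu)$.
\end{proof}

An error is called {\bf negligible} if its $C^s$-norm is $O(2^{-a\nu})$ for all $a$ and $s$. For example, if a trigonometric polynomial has $2^{O(\nu)}$ terms, with frequencies $2^{O(\nu)}$, then rounding its coefficients to $2^{-\nu^2}\B Z$ causes a negligible error.

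\subsection{Proof of Proposition \ref{P:box} for a box of order $r$.}
Let
$$
\delta=2^{-\nu},\qquad M=2^{r\nu},\qquad N=2^{(r+1)\nu},\qquad G_\nu=-M\ell(u-Nf).
$$
We claim that $G_\nu$ has cost $r+1$.

Extend $f$ and $\varphi=(\varphi_1,\ldots,\varphi_r)$ to a slightly larger interval. By the condition on the determinant, there is a smooth $\B R^r$-valued function $v$ such that the derivatives of orders $1,\ldots,r$ of $f-v(t_0)\cdot\varphi$ vanish at $t_0$, for each $t_0$. Consider the $O(2^\nu)$ integers $\alpha$ for which the support of $\chi_\alpha(t)=\chi(t/\delta-\alpha)$ meets $J$. Choose $d_\alpha\in\B Z^r$ at bounded distance from $-Nv(\alpha\delta)$, and put
$$
\psi_\alpha=-Nf-d_\alpha\cdot\varphi,\qquad
H_\alpha(u,t)=-M\chi_\alpha(t)\,\ell(u+\psi_\alpha(t)).
$$
Then
\begin{equation}\label{Eq:windows}
G_\nu=\sum_\alpha H_\alpha(u+d_\alpha\cdot\varphi,\,t).
\end{equation}
Since $N\delta^{r+1}=1$, Taylor's formula gives $|\psi_\alpha^{(s)}|\leq C_s\delta^{-s}$ on the support of $\chi_\alpha$, for all $s\geq1$.

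Regard $H_\alpha$ as a function on the torus with coordinates $(u,t)$. Its Fourier coefficients with $j=0$ vanish, because $\ell$ is odd. For the others, integration by parts gives, for every $s$,
$$
|\widehat H_\alpha(j,l)|\leq C_s\,M\delta\,|\widehat\ell(j)|\,\bigl(1+\delta|l|/|j|\bigr)^{-s}.
$$
In particular their absolute values sum to $O(M)$. Discard the terms with $|j|>\nu^3$ or $|l|>2^{(1+\eps)\nu}$, and round the remaining coefficients. The error is negligible. It remains so after the substitution in \eqref{Eq:windows}, which multiplies $C^s$-norms by $O(N^s)$. We obtain polynomials $H'_\alpha$ of level $\nu$. By Lemma \ref{L:polynomials}, the maps $\phi(H'_\alpha)$ require in total at most
$$
2^{\nu+o(\nu)}\bigl(M+2^{(1+\eps)\nu}\bigr)\leq2^{(r+1+\eps+o(1))\nu}
$$
letters.

The substitution in \eqref{Eq:windows} amounts to conjugation by any word in $S_1,\ldots,S_r$ with exponent sums $d_\alpha$. We have $d_\alpha=O(N)$ and $d_{\alpha+1}-d_\alpha=O(N\delta)$. If each conjugating word is obtained by extending the previous one, they telescope and contribute $O(N)$ letters. The claim now follows from Lemma \ref{L:approximation}.

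The map $V^N$ sends $W$ into $\{|u-Nf|<1/4\}$ and commutes with $\phi(\zeta)$ and $\phi(f)$. Moreover, $\phi(\ell(u))=\phi(\zeta)$ on $W$. So \eqref{Eq:basic} gives
$$
\phi(MNf)=\phi(\ell(u))^M\,V^{-N}\phi(G_\nu)V^N\quad\text{on }W.
$$
The right hand side is a word of length at most $2^{(r+1+o(1))\nu}$, while $MN=2^{(2r+1)\nu}$. Since $\phi(f)$ preserves $W$, such words can be multiplied. Expanding $m$ in base $2^{2r+1}$ finishes the proof.\qed

\subsection{Proof of Proposition \ref{P:box} for an Anosov box.}
We first show how to multiply Hamiltonians. The coordinate $p'$ serves as a register with unknown initial content, in the spirit of \cite{BC}.

\begin{lemma}\label{L:product}
Let $F_1,\ldots,F_d$ be functions of $(x,I)$ with $\sum|F_i|\leq1$. On $U_1$, the map $\phi(F_1\cdots F_d)$ agrees with a word in $\phi(P_d)$ and the maps $\phi(EF_i)$ whose length depends only on $d$.
\end{lemma}

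\begin{proof}
For $\Omega\subset\{1,\ldots,d\}$ let $F_\Omega=\sum_{i\in\Omega}F_i$. The map $\phi(EF_\Omega)$ is the product of the $\phi(EF_i)$ with $i\in\Omega$. On $\{|p'|,|q'|\leq2\}$ it preserves $q'$ and adds $F_\Omega$ to $p'$. Conjugating $\phi(P_d)$ by it, we get the time-one map of a Hamiltonian equal to $\eps_d(p'+F_\Omega)^d$ on this set.

There these Hamiltonians Poisson commute and their flows preserve $p'$. By the choice of $\eps_d$, together they change the coordinate $q'$ of a point of $U_1$ by less than one. Now use the identity
$$
\sum_\Omega(-1)^{d-|\Omega|}(p'+F_\Omega)^d=d!\,F_1\cdots F_d
$$
and raise the resulting word to the power $1/(d!\,\eps_d)$.
\end{proof}

\begin{lemma}\label{L:digits}
Let $K$ be $\ell$ or $\ell^2/2$, and let $N_\nu$ be integers with $|N_\nu|\leq3^\nu$. Then the sequence $K(x-N_\nu f)$ has cost zero. The same holds with $y$ in place of $x$.
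\end{lemma}

\begin{proof}
We may subtract from $K$ its mean value. Fix $0<\eps<1$ and $s$, and write $N=N_\nu$. Up to a negligible error,
$$
K(x-Nf)=\sum_{1\leq|j|\leq\nu^3}\widehat K(j)\,e(jx)\,e(-jNf).
$$
Let $\delta=2^{-\eps\nu}$ and insert the partition of unity $\chi_\alpha(t)=\chi(t/\delta-\alpha)$. On the support of $\chi_\alpha$ replace $f$ by its Taylor polynomial $f_\alpha$ of degree $k$ at $\alpha\delta$. The error in $C^s$ is $O(2^{C\nu}\delta^k)$, where $C$ depends only on $s$. Fix $k$ so that this error is $o(2^{-\nu})$. It remains to treat $O(\nu^32^{\eps\nu})$ terms
\begin{equation}\label{Eq:term}
\widehat K(j)\,e(jx)\,\chi_\alpha(t)\,e(-jNf_\alpha(t)).
\end{equation}

We expand $t$ into digits. Let $L$ be a large fixed integer and $B=\lceil4^{\nu/L}\rceil$. Take a partition of unity $\rho_0+\rho_1=1$ on $S^1$ by functions supported in proper arcs. Take smooth functions $\lambda_0,\lambda_1\colon S^1\to\B R$ such that $\lambda_b(\theta)\equiv\theta$ modulo one on the support of $\rho_b$. For $(b_1,\ldots,b_L)\in\{0,1\}^L$ put
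$$
t_0=t,\qquad t_i=\lambda_{b_i}(B^it),\qquad d_i=Bt_{i-1}-t_i.
$$
Since $J$ embeds in $S^1$, the function $t_0$ also extends to a smooth function of the angle $t$. We have
$$
t=\sum_{i=1}^LB^{-i}d_i+B^{-L}t_L,
$$
and the $d_i$ are integers on the support of $\prod_i\rho_{b_i}(B^it)$.

Substitute this expansion into $-jNf_\alpha$. The result is a polynomial of degree at most $k$ in $d_1,\ldots,d_L,t_L$. The monomials containing $t_L$ have bounded coefficients, since $|jN|\leq B^L$ for large $\nu$. On the above support, the coefficients of the other monomials may be reduced modulo one without changing $e(-jNf_\alpha)$.

Therefore \eqref{Eq:term} is a sum of $2^L$ products, each with a bounded number of factors. Apart from $\widehat K(j)e(jx)$, the factors are $\chi_\alpha(t)$, the functions $\rho_{b_i}(B^it)$, and functions $e(a\mathfrak m)$, where $\mathfrak m$ is a monomial and $a$ is bounded. All factors have modulus at most one.

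A factor of the last two kinds is a smooth function of at most $2k$ of the angles $B^it$. Its derivatives of any order $i$ with respect to these angles are $O(B^{ki})$. Truncating its Fourier series in these angles at frequency $B^{k+1}$ causes a negligible error. At most $(3B^{k+1})^{2k}$ terms remain, which is $O(2^{\eps\nu})$ if $L$ is large enough. Similarly, $\chi_\alpha$ can be truncated at frequency $2^{2\eps\nu}$. All remaining frequencies in $t$ are $2^{O(\nu)}$.

Multiply each factor depending only on $t$ by $e(x)$, and compensate by an additional factor $e(-x)$. Split all factors into real and imaginary parts. Divide them by a fixed integer, so that the smallness condition of Lemma~\ref{L:product} holds, and repeat each product the corresponding fixed number of times. Finally, round the coefficients.

We have approximated $K(x-Nf)$, within $2^{-\nu}$ in $C^s$, by a signed sum of $O(\nu^32^{\eps\nu})$ products. Each product has a bounded number of factors. Each factor is a polynomial of level $\nu$, size $O(2^{2\eps\nu})$ and degree $2^{O(\nu)}$. By Lemmas \ref{L:polynomials} and \ref{L:product}, the time-one map of the sum agrees on $U_1$ with a word in $\Gamma_0$ of length at most $2^{(3\eps+o(1))\nu}$. Lemma \ref{L:approximation} gives the first statement.

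The map $\widehat AS_1\widehat A^{-1}$ adds $\varphi_1+y_0$ to $y$. Using it in place of $S_1$, we can repeat all the above with $y$ in place of $x$.
\end{proof}

We can now finish the proof of the proposition. Let $(N_\nu,N'_\nu)=A^\nu(1,0)$ and
$$
C_\nu=\phi\bigl(-\tfrac12\ell(x-N_\nu f)^2\bigr)\,\phi\bigl(\tfrac12\ell(y-N'_\nu f)^2\bigr).
$$
Write $(x,y)=(N_\nu f,N'_\nu f)+w$. If the entries of $w$ are at most $3/100$ in absolute value, then $C_\nu$ acts on $w$ by
$$
\begin{pmatrix}1&0\\-1&1\end{pmatrix}\begin{pmatrix}1&-1\\0&1\end{pmatrix}=A^{-1}.
$$
By induction, the map
$$
V_\nu=C_\nu\widehat A\cdots C_1\widehat A\,V
$$
adds $(N_\nu f,N'_\nu f)$ to the coordinates $(x,y)$ of every point of $W$. It preserves $I$, so it commutes with $\phi(f)$. By \eqref{Eq:basic} with $M=1$,
$$
\phi(N_\nu f)=V_\nu^{-1}\,\phi\bigl(-\ell(x-N_\nu f)\bigr)\,V_\nu\quad\text{on }W.
$$
All factors preserve $U_1$. By Lemma \ref{L:digits}, the right hand side agrees there with a word of length $2^{o(\nu)}$. We have $N_0=1$ and $2\leq N_{\nu+1}/N_\nu\leq3$. So every $m\geq2$ is a sum of $O(\log m)$ numbers $N_\nu$ with $\nu\leq\log_2m$, and the statement follows.\qed

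\section{Proofs of the results}\label{S:proofs}

We begin with two standard facts.

\begin{lemma}\label{L:extension}
\hfill
\begin{enumerate}
\item Let $e_t\colon Y\to X$ be a path of embeddings of a compact manifold such that the forms $e_t^*(\iota_{\dot e_t}\sigma)$ are exact. Then $e_t=\Phi_te_0$ for a Hamiltonian isotopy $\Phi_t$.
\item Let $\psi$ be a symplectomorphism defined near a closed submanifold $Y\subset X$ and fixing it pointwise. Suppose that $d\psi$ is homotopic to the identity through symplectic automorphisms of $TX|_Y$ fixing $TY$. Then $\psi$ agrees near $Y$ with an element of $\Ham(X,\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), exactness allows us to choose functions $H_t$ on $X$ with $dH_t=-\iota_{\dot e_t}\sigma$ at the points of $e_t(Y)$. They generate $\Phi_t$.

In (2), realise the homotopy by germs of diffeomorphisms fixing $Y$ and joining the identity to $\psi$. The Moser--Weinstein argument with a parameter makes these germs symplectic, keeping $Y$ and the two ends of the path fixed. On a tubular neighbourhood of $Y$ the forms in (1) are then closed and vanish along $Y$. Hence they are exact, and (1) applies.
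\end{proof}

Consider a free orbit of a locally defined Hamiltonian circle action, and a disc in $X$ bounded by it. Trivialise $TX$ over the disc. The differential of the action becomes a loop in $\Sp(2n)$, whose class in $\pi_1(\Sp(2n))=\B Z$ is the {\bf Maslov number} of the disc. For a linear action in a Darboux chart it is the sum of the weights.

\begin{lemma}\label{L:orbits}
Let $\dim X\geq4$. Let $\mu_0$ and $\mu_1$ generate circle actions near free orbits $O_0$ and $O_1$, with $\mu_0(O_0)=\mu_1(O_1)$. Suppose that the orbits bound discs with equal areas and equal Maslov numbers. Then there is $\Psi\in\Ham(X,\sigma)$ such that $\Psi(O_0)=O_1$ and $\mu_1\circ\Psi=\mu_0$ near $O_0$.
\end{lemma}

\begin{proof}
Near a free orbit the action is equivalent to the rotation of $S^1\times\B R\times\B C^{n-1}$. So there is a germ of a symplectomorphism $\psi$ with the required properties.

The two discs, joined by a path, define a homotopy from the inclusion of $O_0$ to $\psi|_{O_0}$ which sweeps out zero total area. By general position we may assume that it is an isotopy $e_t$, constant near its ends. Let $\C A(t)$ be the area swept out up to time $t$. Choose Darboux charts, smoothly in $t$, which meet the curve $e_t$ exactly in a segment of the real $z_1$-axis. Replace this segment by the graph
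$$
z_2=\beta(t)\,a(z_1)+i\C A(t)\,b(z_1).
$$
Here $\beta$ equals one on the support of $\C A$ and vanishes at both ends. The functions $a$ and $b$ are compactly supported and uniformly small, and they oscillate so that $\int a\,db=\pm1$. With the appropriate sign, the new isotopy sweeps out zero area at all times.

By Lemma \ref{L:extension}(1), some $\Phi\in\Ham(X,\sigma)$ agrees with $\psi$ on $O_0$. The differential of $\Phi^{-1}\psi$ along $O_0$ is a loop in the stabiliser of a vector in $\Sp(2n)$. Its degree is the difference of the Maslov numbers, which is zero. The stabiliser retracts onto $\OP{U}(n-1)$, so the loop is contractible in it. Apply Lemma~\ref{L:extension}(2).
\end{proof}

In the boxes constructed below, $I$ generates a free circle action. The next lemma reduces the theorems to the construction of such boxes.

\begin{lemma}\label{L:local}
Let $g$ be a double twist associated with the ball $\{\mu<R\}\subset\B C^k$. Suppose that for every $I_0\in(0,R)$ there is a box in which Proposition \ref{P:box} holds with exponent $\gamma$, and an orbit of $I$ in the interior of its core with the following properties: it lies at the level $I_0$, and it bounds a disc of area $I_0$ and Maslov number $k$. Then $|g^m|\leq m^{\gamma+o(1)}$ in a finitely generated subgroup of $\Ham(X,\sigma)$.
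\end{lemma}

\begin{proof}
An orbit of $\mu$ at the level $I_0$ bounds a disc of area $I_0$ and Maslov number $k$. By Lemma \ref{L:orbits}, a Hamiltonian diffeomorphism conjugates $\tau$, on an invariant neighbourhood of this orbit, to $\phi(f(I))$ on a subset of the core. So on this neighbourhood $\tau^m$ agrees with a word of length at most $m^{\gamma+o(1)}$ in finitely many generators. Near every point of $X$ not lying on such an orbit, $\tau$ is the identity.

Cover $X$ by finitely many of these neighbourhoods. By Banyaga's fragmentation lemma \cite{Ba}, we have $h=h_1\cdots h_l$, where each $h_i\in\Ham(X,\sigma)$ is supported in a member of the cover. Let $w_{i,m}$ be the word which agrees with $\tau^m$ on that member. Then $\tau^mh_i\tau^{-m}=w_{i,m}h_iw_{i,m}^{-1}$ on the whole of $X$. Since $\tau$ commutes with $h\tau h^{-1}$,
$$
g^m=\tau^mh\tau^{-m}h^{-1}=\Bigl(\prod_{i=1}^lw_{i,m}\,h_i\,w_{i,m}^{-1}\Bigr)h^{-1}.
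$$
Adding the $h_i$ to the generators finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T:sharp}.}\label{SS:sharp}
Fix $r$ with $\frac{r+1}{2r+1}<\frac12+\eps$. Take a noncompact complex hyperbolic manifold of finite volume and complex dimension $r+1$. After passing to a finite cover, its toroidal compactification $Y$ is a smooth projective variety whose boundary components are abelian varieties with ample conormal bundles \cite{Mo}. By Hummel and Schroeder \cite{HS}, the cover can be chosen so that $Y$ has a Riemannian metric of nonpositive curvature.

Fix a K\"ahler form on $Y$ and a boundary component $D$ with normal bundle $\C L$. By Moser's theorem, we can identify $D$ with $T^{2r}$ so that the K\"ahler form restricts to a constant form $\omega_0$. The class $c_1(\C L)$ is integral and nondegenerate. So, in suitable linear coordinates on $T^{2r}$, the circle bundle of $\C L$ has a connection form $\alpha$ with
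$$
d\alpha=\sum_{i=1}^re_i\,dx_i\wedge dy_i,\qquad e_i\neq0.
$$
Choose large numbers $\rho_i$ such that the ratios $\rho_i/e_i$ are distinct and the form $\omega'=\sum\rho_i\,dx_i\wedge dy_i-\omega_0$ is nondegenerate. Let
$$
X=(T^2,dx\wedge dy)\times Y\times(T^{2r},\omega').
$$
This manifold is K\"ahler and has a metric of nonpositive curvature.

Let $\Delta\subset D\times T^{2r}$ be the diagonal. It is a symplectic submanifold of $Y\times T^{2r}$ with the form $\sum\rho_i\,dx_i\wedge dy_i$ and normal bundle $\C L\oplus\B C^r$. Hence it has a compact neighbourhood $\C N$ which is the product of a ball in $\B C^r$ and a disc bundle $\{I\leq R\}\subset\C L$. Here $I=\pi|\cdot|^2$, we may take $R<1/4$, and the disc bundle carries the form
$$
\sum(\rho_i+e_iI)\,dx_i\wedge dy_i+dI\wedge\alpha.
$$

Let $v\in\B Z^{2r}$. Consider the constant form $\beta=\iota_v\omega'$ on $\Delta$ and pull it back to $T^2\times\C N$. Let $\psi_t$ be the flow on $T^2\times\C N$ of the vector field whose contraction with $\sigma$ is $\beta$. It is the identity on $T^2$ and on the ball, it preserves $I$, and it moves $x_i$ with speed $\beta(\partial_{y_i})/(\rho_i+e_iI)$.

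We claim that $\psi_1$ extends to a Hamiltonian diffeomorphism of $X$. Let $\theta_t$ be the translation of the last factor of $X$ by $tv$, so that $\theta_1$ is the identity. The embeddings $\theta_t^{-1}\psi_t$ join the inclusion of $T^2\times\C N$ to $\psi_1$. The corresponding one-forms are $\psi_t^*(\beta-\iota_v\sigma)$. They are closed and restrict to zero on $T^2\times\Delta$, so they are exact. Lemma \ref{L:extension}(1) proves the claim.

Given $I_0\in(0,R)$, take a short interval $J$ around $I_0$. Choose a product $Q\times B'$ inside the ball, where $B'$ is a closed ball of dimension $2r-2$. Let
$$
Z=\{I\in J\}\times B',\qquad\zeta=x_1+\cdots+x_r.
$$
Then $T^2\times Z\times Q$ is a box, and $\psi_1$ is a shear with
$$
\varphi(I)=\sum_i\frac{\beta(\partial_{y_i})}{\rho_i+e_iI}.
$$
Since $\omega'$ is nondegenerate, $r$ of these functions form a basis of the span of the functions $(I+\rho_i/e_i)^{-1}$. The determinant formed by the derivatives of orders $1,\ldots,r$ of the latter functions is a nonzero multiple of a Vandermonde determinant with distinct nodes. After reordering the shears and shortening $J$, the box has order $r$.

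The interior of the core contains a fibre circle of $\C L$ at the level $I_0$. It bounds a fibre disc of area $I_0$ and Maslov number one. Let $g$ be a double twist with $F=Y\times T^{2r}$ and $B\subset T^2$ a disc of area $R$. Lemma \ref{L:local} gives the upper bound.

In nonpositive curvature, contraction along geodesics gives a primitive of the lift of $\sigma$ with at most linear growth. Hence the symplectic filling function is at least a constant times $\sqrt m$, and the lower bound is \cite[Theorem 1.6.A]{P}.\qed

\subsection{Proof of Theorem \ref{T:torus}.}\label{SS:torus}
We use Gromov's parametric $h$-principle \cite[3.4.2]{G1}, \cite[Section 12.1]{EM}. Let $(Y,\omega)$ be a closed symplectic manifold with $\dim Y\leq\dim X-4$. A formal symplectic embedding is an embedding $e\colon Y\to X$ with $e^*[\sigma]=[\omega]$, together with a homotopy of $de$, through injective bundle maps over $e$, to a symplectic bundle map. The $h$-principle states that the space of embeddings with $e^*\sigma=\omega$ is weakly homotopy equivalent, by inclusion, to the space of formal ones.

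\begin{lemma}\label{L:tori}
Let $\dim X\geq6$. Every map $T^2\to X$ of area one is homotopic to a symplectic embedding of $(T^2,dx\wedge dy)$. Every path of maps between two such embeddings is homotopic, relative to its ends, to a path $e_t$ of such embeddings. For this path there are a Hamiltonian isotopy $\Phi_t$ and a path of translations $\theta_t$ of $T^2$, starting at the identity, with $\Phi_te_0=e_t\theta_t$.
\end{lemma}

\begin{proof}
A generic path of maps of a surface into $X$ consists of embeddings. The space of two-frames in $\B R^{2n}$ is three-connected. The space of symplectic two-frames is homotopy equivalent to $S^{2n-1}$. Hence there is no obstruction to choosing the formal data over $T^2$, or over $T^2\times[0,1]$ relative to the ends, and the $h$-principle applies.

The forms $e_t^*(\iota_{\dot e_t}\sigma)$ are closed. Composing with translations adds arbitrary constant forms to them, so they can be made exact. Apply Lemma \ref{L:extension}(1).
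\end{proof}

Consider the map $T^3\to X$ from the hypothesis. There is a primitive class in $H_2(T^3;\B Z)$ on which $c_1$ vanishes and $[\sigma]$ is positive. It is represented by a linear subtorus. This subtorus contains the kernel of $c_1$, viewed as a constant two-form. After a linear change of coordinates and a rescaling of $\sigma$, the coordinate subtori of $T^3$ satisfy
\begin{equation}\label{Eq:torus}
\sigma(T_{xy})=1,\qquad c_1(T_{xy})=c_1(T_{xt})=0,\qquad c_1(T_{yt})\neq0.
\end{equation}

By Lemma \ref{L:tori}, we may assume that the map is a loop $e_t$ of symplectic embeddings of $T^2$. The normal bundle of $e_0(T^2)$ is trivial. So this torus has a neighbourhood $T^2\times B'$, where $B'\subset\B C^{n-1}$ is a closed ball.

The Hamiltonian diffeomorphism $\Phi_1$ acts on $T^2\times\{0\}$ as the translation by some $(x_0,y_0)$. Its normal derivative is a map $T^2\to\Sp(2n-2)$. Up to homotopy, this is the clutching map of the bundle over $T^3$ formed by the normal bundles of the embeddings $e_t$. By \eqref{Eq:torus}, its degree is zero along the $x$-circle and is a nonzero integer $-b$ along the $y$-circle.

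For $j=1,2$ consider the symplectomorphism of $T^2\times B'$ given by
$$
(x,y,z)\mapsto\bigl(x+x_0+b\pi|z_j|^2,\ y+y_0,\ z_1,\ldots,e(-by)z_j,\ldots,z_{n-1}\bigr)
$$
and denote it by $\Sigma_j$. It agrees with $\Phi_1$ on $T^2\times\{0\}$, and its normal derivative has the same two degrees. These degrees determine the homotopy class, since $\pi_2(\Sp(2n-2))=0$. Apply Lemma \ref{L:extension}(2) to $\Phi_1^{-1}\Sigma_j$. After shrinking $B'$, both $\Sigma_1$ and $\Sigma_2$ extend to elements of $\Ham(X,\sigma)$.

Let a double twist associated with a ball in $\B C^k$ be given, and let $I_0>0$. Choose coprime integers with $k_1+k_2=k$ and put
$$
I=k_1\pi|z_1|^2+k_2\pi|z_2|^2.
$$
If $k_1$ is large then $I$ takes the value $I_0$ at an interior point of $B'$ with $z_1z_2\neq0$. The orbit of this point under the circle action generated by $I$ is free. It bounds a disc in $B'$ of area $I_0$ and Maslov number $k$.

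Constant rotations of $z_1$ and $z_2$ are Hamiltonian. Composing $\Sigma_1^{k_1}\Sigma_2^{k_2}$ with such a rotation, we get an element $S\in\Ham(X,\sigma)$ which acts on $T^2\times B'$ by
$$
S(x,y,z)=\bigl(x+kx_0+bI,\ y+ky_0,\ (-by)\cdot z\bigr).
$$
The dot denotes the circle action.

The chosen orbit has a neighbourhood in $B'$ of the form $S^1\times J\times Q\times B''$, with the circle acting on the first factor. Here $B''$ is a ball of dimension $2n-6$, and the orbit lies over the centres of $Q$ and $B''$. Take $Z=S^1\times J\times B''$ and $\zeta=0$. Then $S$ is a shear with $\varphi=kx_0+bI$. For short $J$ we obtain a box of order one. Lemma \ref{L:local} applies with $\gamma=2/3$.\qed

\subsection{Proof of Theorem \ref{T:U}.}\label{SS:U}
Let $T_A$ be the mapping torus of $A\colon T^2\to T^2$. We shall show that the conclusion holds whenever $\dim X\geq8$ and the following condition is satisfied.

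\begin{quote}
$(*)$ There is a map $T^3\to X$ satisfying \eqref{Eq:torus}, up to a rescaling of $\sigma$, whose restriction to $T_{xy}$ extends to a map $T_A\to X$ pulling $c_1$ back to zero in $H^2(T_A;\B Z)$.
\end{quote}

The extension gives a path of maps from $e_0$ to $e_0\circ A$. By Lemma \ref{L:tori}, we may assume that it consists of symplectic embeddings. We get a Hamiltonian diffeomorphism which acts on $e_0(T^2)$ as an affine map with linear part $A$. This affine map has a fixed point, which we take as the origin.

The normal bundles of the embeddings in this path form a bundle over $T_A$ with vanishing first Chern class. Since $T_A$ is three-dimensional, the bundle is trivial. Use its trivialisation to define the neighbourhood $T^2\times B'$. The normal derivative of our Hamiltonian diffeomorphism is then null-homotopic. By Lemma \ref{L:extension}(2), after shrinking $B'$, the map $A\times\OP{Id}$ extends to some $\widehat A\in\Ham(X,\sigma)$.

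Now carry out the construction of Section \ref{SS:torus} in this neighbourhood. Since $2n-6\geq2$, we may replace $B''$ by the product of $Q'$ and a ball. The resulting boxes are Anosov, so Lemma \ref{L:local} applies with $\gamma=0$. It remains to verify $(*)$ in the two cases.

{\em Case (1).} There are spheres $s_0$ and $s_1$ in $X$ with $c_1(s_0)=0$, $\sigma(s_0)>0$ and $c_1(s_1)\neq0$. Map the two-skeleton of $T^3$ to $S^2\vee S^2$ as follows. Collapse the one-skeleton and $T_{xt}$, and send $T_{xy}$ and $T_{yt}$ with degree one to the first and second sphere respectively. The attaching map of the three-cell becomes null-homologous, and hence null-homotopic. So the map extends to $T^3$, and its composition with $s_0\vee s_1$ satisfies \eqref{Eq:torus} after a rescaling of $\sigma$.

Maps $T^2\to S^2$ are classified by their degree. Hence the collapse of $T_{xy}$ extends to a map $T_A\to S^2$. Composing it with $s_0$ proves $(*)$.

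{\em Case (2).} Let $Y$ be the mapping torus of $A\oplus A^{-1}$ acting on $T^4$. Denote the coordinates on the fibre by $(x,y,x',y')$ and the coordinate on the base by $s$. Let $P=Y\times S^1\times T^4$, with the coordinate $s'$ on $S^1$ and the standard form $\omega_0$ on the last factor. Since $A$ is symmetric,
$$
\omega=dx\wedge dx'+dy\wedge dy'+ds\wedge ds'+\omega_0
$$
is a symplectic form on $P$. The manifold $P$ is aspherical. Its symplectic tangent bundle is pulled back from a circle, so it is trivial. The class $[\omega]$ is rational, because $H^2(Y;\B R)$ injects into the cohomology of the fibre.

Let $a$ be an integral lift of a positive multiple of $[\omega]$. By Donaldson \cite[Theorem 1, Proposition 39]{D}, for every large $d$ the class $d\cdot a$ is Poincar\'e dual to a symplectic submanifold $X^8\subset P$ whose inclusion is an isomorphism on $\pi_i$ for $i\leq3$. In particular $\pi_2(X)=0$, and every map of a three-complex into $P$ can be deformed into $X$. We have $c_1(X)=-d\cdot a|_X$.

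The form $\omega$ vanishes on $T_A=\{x'=y'=0\}\subset Y$, so $a|_{T_A}$ is a torsion class. Choose $d$ divisible by its order. The closed form $dx\wedge dy$ is well defined on $P$. Equip $X$ with
$$
\sigma=(\omega+\eps\,dx\wedge dy)|_X,
$$
which is symplectic for small $\eps>0$. Deform into $X$ the union of $T_A$ and the three-torus $\{x'=s=0\}\subset Y$. Taking $t=y'$, we obtain $(*)$.\qed

\section{Boundedness properties}\label{S:bounded}

\begin{proof}[Proof of Theorem \ref{T:undistorted}]
We follow \cite[Sections 4 and 5.1]{GK}, combining the action with the Maslov index as in \cite{Py}. Let $\Lambda\to X$ be the bundle of Lagrangian planes. Choose a compatible almost complex structure. The square of the determinant maps $\Lambda$ to the circle bundle of $(\det TX)^{\otimes2}$. Let $\eta$ be the pullback of a connection form. It represents the Maslov class on each fibre, and $d\eta=-2\rho$, where $\rho$ is a form on $X$ representing $c_1$.

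Let $\widetilde\Lambda$ be the pullback of $\Lambda$ to the universal cover of $X$. Let $\kappa$ be a bounded primitive of the lift of $a\sigma+b\rho$. The one-form
$$
\lambda=\kappa+\tfrac b2\,\eta
$$
on $\widetilde\Lambda$ is bounded and satisfies $d\lambda=a\sigma$.

The group $\Ham(X,\sigma)$ acts on the universal cover by lifting isotopies (see \cite[Section 3.5]{GK}), and hence on $\widetilde\Lambda$. Let $g_t$ be an isotopy generated by $H_t$, and let $Y_t$ be the induced vector field on $\widetilde\Lambda$. Then $g_1^*\lambda-\lambda=d\C K(g_1)$, where
$$
\C K(g_1)=\int_0^1\bigl(\lambda(Y_t)-aH_t\bigr)\circ g_t\,dt.
$$
This function is bounded because $\Lambda$ is compact. Modulo constants we have $\C K(gg')=\C K(g)\circ g'+\C K(g')$. So, on a finitely generated subgroup, the oscillation of $\C K(g)$ is at most a constant times $|g|$.

Now let $g$ be a double twist. Fix a point $o\in F$, a Lagrangian plane $L\subset T_oF$ and a lift of $\{o\}\times B$ to the universal cover. For $s\geq0$ with $\pi s^2<R$ and $\theta\in S^1$, let $\Theta(s,\theta)\in\widetilde\Lambda$ be the plane $L\oplus e(\theta)\,i\B R^k$ at the point $(o,(e(\theta)s,0,\ldots,0))$. Put $I=\pi s^2$. This plane lies in the kernel of $d\mu$, so
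$$
g\,\Theta(s,\theta)=\Theta(s,\theta+f'(I)).
$$
The form $\Theta^*\lambda$ has differential $a\,dI\wedge d\theta$, and its integral over the circle $s=0$ is $bk$. Hence it differs from $(aI+bk)\,d\theta$ by an exact form. On a compact annulus $0\leq I\leq R'$ containing the support of $f$ we get, up to an additive constant,
$$
\C K(g^m)\circ\Theta=m\int_0^I(aw+bk)f''(w)\,dw+O(1).
$$
The function $f''$ is not identically zero, and $aw+bk$ has at most one zero. So the integral is not constant. The oscillation of $\C K(g^m)$ grows linearly, and therefore so does $|g^m|$.
\end{proof}

\section{Applications}\label{S:applications}

\subsection{Manifolds with hyperbolic fundamental group}

\begin{proof}[Proof of Corollary \ref{C:dichotomy}]
If the two classes are independent on $\pi_2(X)$, then Case (1) of Section \ref{SS:U} provides a map $T^3\to X$ to which Theorem \ref{T:torus} applies.

Otherwise a nontrivial combination of them vanishes on $\pi_2(X)$, and so comes from $H^2(\pi_1(X);\B R)$. For a word hyperbolic group every such class is bounded \cite{Min}. Bounded classes are hyperbolic \cite{K}, so Theorem \ref{T:undistorted} applies.
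\end{proof}

\subsection{Dependence on the symplectic form}

\begin{example}
\hfill
\begin{enumerate}
\item Equip $\B{CP}^2\times\B{CP}^2$ with a product of multiples of the Fubini--Study form. If the lines in the two factors have equal areas, every double twist is undistorted. If the areas differ, every double twist is a U-element of some finitely generated subgroup.
\item Let $X$ be a smooth ample divisor in an abelian fourfold, and let $\sigma$ be the restriction of a flat K\"ahler form $\omega$. By the Lefschetz theorem, $\pi_2(X)=0$ and every linear three-torus can be deformed into $X$. By adjunction, $c_1$ is the restriction of $-[X]$. Two nonproportional linear symplectic forms are independent on some rational three-plane. Hence a double twist is distorted if and only if $[\omega]$ is not a multiple of $[X]$.
\item Let $Y$ be the surface of Section \ref{SS:sharp} for $r=1$, and let $j\colon T^2\to Y$ parametrise a boundary curve. Then $j^*c_1\neq0$. The map $(x,y,t)\mapsto(x,y,j(y,t))$ into $T^2\times Y$ satisfies the hypothesis of Theorem \ref{T:torus}. So $T^2\times Y$ is an aspherical K\"ahler six-manifold in which every nonempty open set supports a distorted element. Moreover, a double twist of $T^2$, which is undistorted, becomes distorted after taking its product with the identity of $Y$.
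\end{enumerate}
\hfill$\diamondsuit$
\end{example}

Our results do not produce actions of lattices, and they leave the following cases undecided.

\begin{question}
Is there a distorted Hamiltonian diffeomorphism of a closed four-manifold with $\pi_2=0$? In higher dimensions, is a double twist distorted whenever no nontrivial combination of $[\sigma]$ and $c_1$ is hyperbolic? Can $m^{o(1)}$ in Theorem \ref{T:U} be replaced by $O(\log m)$?
\end{question}

\end{document}
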